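\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}

\title{Sard's theorem for $p$-harmonic functions\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cr}{\mathscr{S}}
\newcommand{\II}{\mathrm{II}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We prove that the critical values of a $p$-harmonic function on a three-dimensional Riemannian manifold form a set of measure zero, for every $1<p<\infty$. Hence almost every level set is a smooth surface. In fact the critical values have dimension at most $1-\beta$, where $\beta>0$ depends only on $p$, and this bound holds for equations whose coefficients are merely H\"older continuous. In that generality dimension three is the threshold: for all $n\ge4$ and $p>2$ we construct H\"older coefficients and a solution whose critical values fill an interval.

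\medskip
\noindent\textit{MSC2020:} 35J92, 35B38, 35B65, 58K05.

\medskip
\noindent\textbf{Keywords:} $p$-Laplacian, Morse--Sard theorem, critical set, level sets.
\end{abstract}

\section{Introduction}

This article concerns the critical values of weak solutions to
\begin{equation}\label{eq}
\dv\Big(\langle A(X)Du,Du\rangle^{\frac{p-2}{2}}A(X)Du\Big)=0
\end{equation}
in a domain $\Omega\subset\R^n$, where $1<p<\infty$ and $A$ is a H\"older continuous field of positive definite matrices. For $A=I$ the solutions are the $p$-harmonic functions. The choice $A=(\det g)^{1/p}g^{-1}$ gives the $p$-Laplacian of a Riemannian metric $g$, and $A=\varsigma^{2/p}I$ gives $\dv(\varsigma|Du|^{p-2}Du)=0$. Solutions are of class $C^1$, and the equation degenerates on the critical set
\[
\Cr(u):=\{X\in\Omega: Du(X)=0\}.
\]
The Sard problem asks whether $u(\Cr(u))$ has Lebesgue measure zero.

\medskip

The theorem of Morse and Sard \cite{Mo,Sa} gives this conclusion for any function of class $C^n$, and $W^{n,1}$ is also enough \cite{BKK}. Whitney's example \cite{W} shows that $C^{n-1}$ is not. A $p$-harmonic function is smooth off $\Cr(u)$, but across that set the general theory only yields $C^{1,\alpha}$, see \cite{DiB,Le,To}. The exponent $\alpha$ has recently been improved, for instance in \cite{LL,MWZ}. No such improvement can bring the classical theorem within reach, since for $p>2$ there are solutions that are not $C^2$ \cite{IM}. In the plane the difficulty is bypassed, because the critical points of a nonconstant $p$-harmonic function are isolated \cite{Ma1}. For $n\ge3$ and $p\ne2$ it is not even known whether $\Cr(u)$ can have interior points and, to our knowledge, the Sard problem has been open.

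\medskip

The question arises whenever one integrates over level sets. This is how Minkowski inequalities are proved in \cite{AFM}, and the Riemannian Penrose inequality in \cite{AMMO}. Dimension three is of particular interest, because the monotonicity formulas related to scalar curvature apply the Gauss--Bonnet theorem to $\{u=t\}$; see also \cite{CCLT,HMT}. In the absence of a Sard theorem, one regularizes the equation or works with weak surfaces. The closest earlier result we know of is due to Benatti, Pluda and Pozzetta \cite{BPP}. They show that almost every level set of a $p$-capacitary potential is a curvature varifold, and they obtain a Gauss--Bonnet type theorem for these objects.

\medskip

We solve the Sard problem in dimension three, for all $p\in(1,\infty)$, with a power rate that does not depend on the coefficients. In higher dimensions we bound the size of the critical set inside almost every level. We also show that for $n\ge4$ and $p>2$ the Sard property fails in the class \eqref{eq}. For smooth or constant coefficients and $n\geq 4$ we do not decide it.

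\medskip

Let us describe the argument. Teixeira \cite{Te} discovered that, at points of $\Cr(u)$, a solution is asymptotically as regular as solutions of the constant coefficient equation, however poor the H\"older exponent of the coefficients. At a critical point one only needs to subtract constants from $u$, and this preserves the equation. A gain obtained at one scale, by $C^1$ compactness, can therefore be repeated at every scale. We apply this principle to the whole critical set at once. The quantity to be improved is
\begin{equation}\label{cost}
\sum_i\osc_{B_{2r_i}(X_i)}u,\qquad\text{where the balls $B_{r_i}(X_i)$ cover $\Cr(u)$}.
\end{equation}
It bounds the measure of the critical values, it ignores additive constants, and for a finite covering it is stable under $C^1$ convergence. So it is enough to make \eqref{cost} small for $p$-harmonic functions.

This is where the dimension enters. In $\R^3$ the energy $\int\big|D|Du|^{1/2}\big|^2$ scales exactly like the oscillation of $u$. At a critical point, either $Du$ vanishes to high order, which is harmless, or there are small balls on which this energy dominates the oscillation. Thus \eqref{cost} can be made small as soon as the energy is finite. For $p<3$ finiteness follows from a theorem of Sarsa \cite{Sar}. To reach every $p$ we combine a Bochner identity with the Gauss--Bonnet theorem on level sets of regularized solutions, a combination that we borrow from Stern \cite{St} and \cite{AMMO}.

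\medskip

Section \ref{s:tools} collects the known results we use, and Section \ref{s:main} contains the statements. The energy estimate is proved in Section \ref{s:hess}. The covering is built in Section \ref{s:cover}, transferred to varying coefficients in Section \ref{s:approx}, and iterated in Section \ref{s:iter}. Section \ref{s:ex} gives the counterexample.

\section{Setting and known tools}\label{s:tools}

We assume that $A(X)$ is symmetric and that, for some $\Lambda\ge1$ and $0<\theta<1$,
\begin{equation}\label{hyp}
\Lambda^{-1}I\le A(X)\le\Lambda I,\qquad |A(X)-A(Y)|\le\Lambda|X-Y|^\theta .
\end{equation}
Solutions are weak solutions in $W^{1,p}_{\rm loc}$; they are locally bounded. If $u$ is a solution, so is $c_1u+c_2$ for any constants $c_1,c_2$. We write $B_r=B_r(0)$.

\begin{theorem}[\cite{DiB,Le,To}, and \cite{Li,Ma2} for H\"older coefficients]\label{t:C1}
Let $u$ be a bounded solution of \eqref{eq} in $B_2$, under \eqref{hyp}. There is $\alpha=\alpha(n,p,\Lambda,\theta)>0$ such that, for each $R<2$,
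\[
\|Du\|_{C^{0,\alpha}(\overline B_R)}\le C(n,p,\Lambda,\theta,R)\,\osc_{B_2}u .
\]
\end{theorem}

By scaling, a function $h$ that is $p$-harmonic in $B_{2r}(X)$ satisfies
\begin{equation}\label{scaleinv}
[Dh]_{C^{0,\alpha}(\overline B_r(X))}\le Cr^{-\alpha}\sup_{B_{2r}(X)}|Dh|,
\end{equation}
with $C$ and $\alpha$ depending only on $n$ and $p$.

We also need the usual regularization, see \cite{DiB,Le,To}. Let $h$ be $p$-harmonic near $\overline B_1$, and let $h_\epsilon\in h+W^{1,p}_0(B_1)$ solve
\begin{equation}\label{reg}
\dv\Big((\epsilon^2+|Dh_\epsilon|^2)^{\frac{p-2}2}Dh_\epsilon\Big)=0 .
\end{equation}
Then $h_\epsilon$ is smooth in $B_1$, obeys the maximum principle, and converges to $h$ in $C^1_{\rm loc}(B_1)$ as $\epsilon\to0$.

The last tool will only be used for $n\ge4$.

\begin{theorem}[\cite{Sar}]\label{t:Sarsa}
Let $h$ be $p$-harmonic in an open subset of $\R^n$ and let $s>-1-\frac{p-1}{n-1}$. Then $|Dh|^{\frac{p-2+s}{2}}Dh\in W^{1,2}_{\rm loc}$. In particular,
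\[
|Dh|^{\sigma/2}\in W^{1,2}_{\rm loc}\qquad\text{for all }\ \sigma>\frac{(p-1)(n-2)}{n-1}.
\]
\end{theorem}

\section{Main results and some consequences}\label{s:main}

We begin with the statement that motivated this work.

\begin{theorem}\label{t:manifold}
For each $1<p<\infty$ there is $\beta=\beta(p)>0$ with the following property. Let $u$ be $p$-harmonic on an open subset of a smooth Riemannian $3$-manifold. Then the set of critical values of $u$ has Hausdorff dimension at most $1-\beta$. In particular it has Lebesgue measure zero.
\end{theorem}

Since $u$ is smooth off its critical set, and a connected null subset of $\R$ has at most one point, we obtain the following.

\begin{corollary}
In the setting of Theorem \ref{t:manifold}, for almost every $t$ the set $\{u=t\}$ is empty or is a smooth embedded surface, near which $u$ is smooth and $Du\neq0$. Moreover, $u$ is constant on each connected subset of its critical set.
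\end{corollary}

Thus the classical Gauss--Bonnet theorem applies to almost every compact level set of a $p$-capacitary potential or a $p$-Green function on a $3$-manifold.

Theorem \ref{t:manifold} follows, using countably many charts, from the next estimate. As in Yomdin's quantitative Sard theorem for smooth maps \cite{Y}, it also controls the nearly critical values.

\begin{theorem}\label{t:main}
Let $n=3$ and $1<p<\infty$. There is $\beta=\beta(p)\in(0,1)$ such that the following holds. Let $u$ be a bounded solution of \eqref{eq} in $\Omega$, under \eqref{hyp}, and let $\Omega'\Subset\Omega$. For $0<\delta<1$ put
\[
\mathcal V_\delta:=\{u(X):X\in\Omega',\ |Du(X)|\le\delta\}.
\]
Then
\[
\big|\{t\in\R:\dist(t,\mathcal V_\delta)\le\delta\}\big|\le C\delta^\beta,
\]
where $C$ depends only on $p,\Lambda,\theta,\Omega',\Omega$ and $\osc_\Omega u$. In particular $u(\Cr(u)\cap\Omega')$ has upper Minkowski dimension at most $1-\beta$.
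\end{theorem}

In any dimension, the coarea formula shows that $\Cr(u)\cap\{u=t\}$ is $\mathcal H^{n-1}$-null for almost every $t$. Our proof improves this for all $n$ and $p$.

\begin{theorem}\label{t:high}
Let $n\ge4$ and let $u$ solve \eqref{eq}, under \eqref{hyp}. For almost every $t\in\R$,
\[
\begin{aligned}
&\mathcal H^{n-3}\big(\Cr(u)\cap\{u=t\}\big)=0&&\text{if }\ p<2+\tfrac1{n-2},\\
&\dim_{\mathcal H}\big(\Cr(u)\cap\{u=t\}\big)\le n-1-\frac{2(n-1)}{(n-2)(p-1)}&&\text{if }\ p\ge2+\tfrac1{n-2}.
\end{aligned}
\]
\end{theorem}

Finally, Theorem \ref{t:main} does not extend to any higher dimension. For $p>2$, let $\mu\in(2,4)$ be the positive root of
\begin{equation}\label{mu}
\mu(\mu-1)=(p-1)(4-\mu),\qquad\text{and put}\quad \gamma:=\frac{\mu}{\mu-1}\in\Big(\frac43,2\Big).
\end{equation}

\begin{theorem}\label{t:ex}
Let $n\ge4$, $p>2$ and $0<\theta<2-\gamma$. There are symmetric matrix fields $A$ on $(-1,1)^n$, with $\|A-I\|_{C^{0,\theta}}$ arbitrarily small, for which \eqref{eq} has a solution whose critical values contain an interval.
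\end{theorem}

\section{A Hessian estimate in dimension three}\label{s:hess}

The aim of this section is the following proposition. For $p\ge3$ it lies outside the range of Theorem \ref{t:Sarsa}.

\begin{proposition}\label{p:hess}
Let $1<p<\infty$ and let $h$ be $p$-harmonic in an open subset of $\R^3$. Then $|Dh|^{1/2}\in W^{1,2}_{\rm loc}$.
\end{proposition}

Fix a radially nonincreasing function $\zeta=\zeta(|X|)\in C_c^\infty(B_1)$, with $\zeta=1$ in $B_{1/2}$ and $|D\zeta|^2\le C\zeta$. We first localize the Gauss--Bonnet theorem.

\begin{lemma}\label{l:GB}
Let $\Sigma$ be a smooth surface, properly embedded in $B_1\subset\R^3$ and without compact components. Let $K$ be its Gauss curvature and $\II$ its second fundamental form. Then
\[
\int_\Sigma K\zeta\le 2\int_\Sigma|D\zeta|\,(|\II|+2).
\]
\end{lemma}

\begin{proof}
For almost every $r\in(0,1)$ the sphere $\partial B_r$ is transversal to $\Sigma$, so $\Sigma_r=\Sigma\cap\overline B_r$ is a compact surface with boundary. Each component of $\Sigma_r$ has nonempty boundary, hence Euler characteristic at most one. Therefore $\chi(\Sigma_r)$ is at most the number of boundary curves. Let $\mathbf k$ be the curvature vector of these curves in $\R^3$. By Fenchel's theorem each of them has total curvature at least $2\pi$. The geodesic curvature satisfies $|k_g|\le|\mathbf k|$, and so
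\begin{equation}\label{GB1}
\int_{\Sigma_r}K=2\pi\chi(\Sigma_r)-\int_{\partial\Sigma_r}k_g\le2\int_{\partial\Sigma_r}|\mathbf k| .
\end{equation}
The vector $\mathbf k$ lies in the plane spanned by $X/r$ and the unit normal $\nu$ of $\Sigma$. We have $|\mathbf k\cdot\nu|\le|\II|$ and $|\mathbf k\cdot X/r|=1/r$. The sine of the angle between these two unit vectors is $\big|\nabla_\Sigma|X|\big|$. Hence
\[
|\mathbf k|\,\big|\nabla_\Sigma|X|\big|\le|\II|+1/r .
\]
Multiply \eqref{GB1} by $-\zeta'(r)\ge0$, which vanishes for $r<1/2$, and integrate in $r$. The coarea formula on $\Sigma$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:hess}]
We may assume that $h$ is $p$-harmonic near $\overline B_1$. Let $v=h_\epsilon$ be as in \eqref{reg}, and put $w=|Dv|$ and $G=\{w>0\}$. On $G$ let $\nu=Dv/w$. In an orthonormal frame whose last vector is $\nu$, write
\[
D^2v=\begin{pmatrix}T&b\\ b^{t}&a\end{pmatrix},
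\]
where $T$ is a symmetric $2\times2$ matrix, $b\in\nu^\perp$ and $a\in\R$. Equation \eqref{reg} reads
\[
\tr T=-\kappa a,\qquad \kappa:=1+(p-2)\frac{w^2}{\epsilon^2+w^2},
\]
and $\kappa$ lies between $1$ and $p-1$. Consequently
\begin{equation}\label{detT}
-2\det T=|T|^2-\kappa^2a^2,\qquad |T|^2\ge\tfrac12\kappa^2a^2 .
\end{equation}
Consider on $G$ the vector field
\[
\mathbf Y:=\frac{D^2v\,Dv-\Delta v\,Dv}{w}=b+\kappa a\,\nu .
\]
We have $Dw=b+a\nu$ and $\dv(w\mathbf Y)=|D^2v|^2-(\Delta v)^2$. It follows that
\begin{equation}\label{boch}
\mathbf Y\cdot Dw=|b|^2+\kappa a^2\ge0,\qquad
w\dv\mathbf Y=-2\det T+|b|^2+\kappa a^2 .
\end{equation}

\emph{Step 1: integration by parts.} Where $\kappa\le3/2$, \eqref{detT} and \eqref{boch} give
\begin{equation}\label{nearcrit}
w\dv\mathbf Y\ge\tfrac16|T|^2+|b|^2+\tfrac18\kappa a^2\ge c(p)|D^2v|^2 .
\end{equation}
For fixed $\epsilon$, this applies wherever $w$ is small enough. On the remaining part of the support of $\zeta$, both $\dv\mathbf Y$ and $|D^2v|^2/w$ are bounded. Let $\eta$ be smooth and nondecreasing, with $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$. Since $\mathbf Y\cdot Dw\ge0$, for $\delta>0$ we have
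\[
\int\zeta\,\eta(w/\delta)\dv\mathbf Y\le-\int\eta(w/\delta)\,\mathbf Y\cdot D\zeta\le C\int_G|D\zeta||D^2v| .
\]
Let $\delta\downarrow0$ and use monotone convergence. We find that $\zeta\dv\mathbf Y$ is integrable on $G$, and
\begin{equation}\label{step1}
\int_G\zeta\dv\mathbf Y\le C\int_G|D\zeta||D^2v|,\qquad C=C(p).
\end{equation}
By \eqref{nearcrit}, $\zeta|D^2v|^2/w$ is integrable on $G$ as well.

\emph{Step 2: the determinant term.} Since $v$ is smooth, almost every $t$ is a regular value of $v$. For such $t$, the surface $\{v=t\}$ has no compact component. Indeed, such a component would enclose a region in $B_1$ where $v\equiv t$, by the maximum principle. On $\{v=t\}$ we have $K=\det T/w^2$ and $|\II|=|T|/w$. Integrating Lemma \ref{l:GB} in $t$, by the coarea formula, yields
\begin{equation}\label{step2}
\int_G\zeta\,\frac{\det T}{w}\le2\int_G|D\zeta|\,(|T|+2w).
\end{equation}

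\emph{Step 3: conclusion.} Let $s=1/(2\max\{1,p-1\})$. By \eqref{detT} and \eqref{boch}, at every point of $G$,
\[
w\dv\mathbf Y+2(1-s)\det T=s|T|^2+|b|^2+\kappa(1-s\kappa)a^2\ge c(p)|D^2v|^2 .
\]
Thus \eqref{step1} and \eqref{step2} give
\[
\int_G\zeta\frac{|D^2v|^2}{w}\le C\int_G|D\zeta|\big(|D^2v|+w\big)
\le\frac12\int_G\zeta\frac{|D^2v|^2}{w}+C\int_{\operatorname{supp}\zeta}w .
\]
The left side is finite by Step 1, so we may absorb. The function $w$ is locally Lipschitz, $|Dw|\le|D^2v|$, and $Dw=0$ almost everywhere off $G$. Hence
\[
\int_{B_{1/2}}\big|D\sqrt{w+\epsilon}\,\big|^2\le C(p)\int_{\operatorname{supp}\zeta}w .
\]
As $\epsilon\to0$, $w\to|Dh|$ locally uniformly. Weak compactness in $W^{1,2}(B_{1/2})$ finishes the proof.
\end{proof}

\section{Covering the critical set of a $p$-harmonic function}\label{s:cover}

In Sections \ref{s:cover}--\ref{s:iter} we fix $n\ge3$, $p$, and an exponent $\sigma\ge1$ such that
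\begin{equation}\label{adm}
|Dh|^{\sigma/2}\in W^{1,2}_{\rm loc}\quad\text{for every $p$-harmonic function $h$ of $n$ variables}.
\end{equation}
We set
\[
d:=n-1-\frac2\sigma\ge0 .
\]
When $n=3$, Proposition \ref{p:hess} allows us to take $\sigma=1$ and $d=0$. Empty families of balls are allowed in what follows.

\begin{lemma}\label{l:cover}
Let $h$ be $p$-harmonic in $B_2$. Then $\Cr(h)\cap\overline B_1$ is covered by finitely many balls $B_{r_i}(X_i)$, with $X_i\in\overline B_1$ and $r_i\le1/4$, such that
\[
\sum_ir_i^d\osc_{B_{2r_i}(X_i)}h\le\frac14 .
\]
\end{lemma}

\begin{proof}
Put $S=\Cr(h)\cap\overline B_1$, $g=|Dh|^{\sigma/2}$ and $m(X,s)=\sup_{B_s(X)}|Dh|$. Let $0<\tau<1/20$. For each $X\in S$ there is $s\in(0,\tau)$ such that
\[
\text{(i)}\quad m(X,10s)\le\tau s^2,\qquad\text{or}\qquad\text{(ii)}\quad 0<m(X,10s)\le10^3\,m(X,s).
\]
Indeed, if (ii) fails for all $s<\tau$, then $m(X,s)\le10^{-3}m(X,10s)$ for all such $s$. Hence $m(X,s)=O(s^3)$, and (i) holds for small $s$.

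Suppose that (ii) holds, and write $m=m(X,s)$. By \eqref{scaleinv},
\[
[Dh]_{C^{0,\alpha}(\overline B_s(X))}\le Cs^{-\alpha}m .
\]
Now $|Dh|$ vanishes at $X$ and equals $m$ somewhere in $\overline B_s(X)$. So each of the sets $\{|Dh|\le m/4\}$ and $\{|Dh|\ge m/2\}$ fills at least a fraction $c(n,p)$ of $B_s(X)$. The Poincar\'e inequality for $g$, together with (ii), gives
\begin{equation}\label{lower}
s^{n-2}\,m(X,10s)^\sigma\le C\int_{B_s(X)}|Dg|^2 .
\end{equation}

By compactness of $S$ and Vitali's lemma, we can select finitely many disjoint balls $B_{s_i}(X_i)$, each of type (i) or (ii), such that the concentric balls of radii $r_i=5s_i$ cover $S$. Disjointness implies $\sum s_i^n\le C$. Writing $m_i=m(X_i,10s_i)$, we have
\[
\sum_ir_i^d\osc_{B_{2r_i}(X_i)}h\le C\sum_is_i^{\,n-2/\sigma}m_i .
\]
Since $\sigma\ge1$, the balls of type (i) contribute at most $C\tau\sum s_i^n\le C\tau$. By H\"older's inequality and \eqref{lower}, the other balls contribute at most
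\[
C\Big(\sum s_i^n\Big)^{1-\frac1\sigma}\Big(\sum_{\text{type (ii)}}s_i^{n-2}m_i^\sigma\Big)^{\frac1\sigma}
\le C\Big(\int_{\{\dist(\cdot,S)<\tau\}}|Dg|^2\Big)^{\frac1\sigma}.
\]
As $\tau\to0$, the last integral tends to $\int_S|Dg|^2$. This is zero, because the Sobolev function $g$ vanishes on $S$. The constants do not depend on $\tau$, so it remains to take $\tau$ small.
\end{proof}

No information on the size of $\Cr(h)$ was needed. In particular the argument does not rely on unique continuation.

\section{Approximation and the one-step covering}\label{s:approx}

We now make Lemma \ref{l:cover} uniform and extend it to nearly constant coefficients. Let $\mathcal K$ be the set of restrictions to $\overline B_{3/2}$ of $p$-harmonic functions $h\colon B_2\to[0,1]$. By Theorem \ref{t:C1}, $\mathcal K$ is compact in $C^1(\overline B_{3/2})$. The first lemma is a version of \cite[Lemma 4.1]{Te}.

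\begin{lemma}\label{l:approx}
Given $\eta>0$, there is $\varepsilon=\varepsilon(n,p,\theta,\eta)\in(0,1/2)$ with the following property. If $u$ solves \eqref{eq} in $B_2$ and
\begin{equation}\label{small}
0\le u\le1,\qquad\|A-I\|_{C^{0,\theta}(B_2)}\le\varepsilon,
\end{equation}
then $\|u-h\|_{C^1(\overline B_{3/2})}<\eta$ for some $h\in\mathcal K$.
\end{lemma}

\begin{proof}
Otherwise there are solutions $u_j\colon B_2\to[0,1]$, with coefficients $A_j\to I$ in $C^{0,\theta}$, at distance at least $\eta$ from $\mathcal K$. By Theorem \ref{t:C1}, a subsequence converges in $C^1_{\rm loc}(B_2)$. Passing to the limit in the weak formulation shows that the limit is $p$-harmonic. This is a contradiction.
\end{proof}

\begin{lemma}\label{l:key}
There are $\varrho=\varrho(n,p,\sigma)\in(0,1/2)$ and $\varepsilon_0=\varepsilon_0(n,p,\sigma,\theta)>0$ such that the following holds. Let $u$ solve \eqref{eq} in $B_2$ and satisfy \eqref{small} with $\varepsilon=\varepsilon_0$. Then there are finitely many points $X_i\in\overline B_1$, radii $r_i\le1/4$ and numbers $\lambda_i\ge\varrho$ such that
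\[
\{|Du|\le\varrho\}\cap\overline B_1\subset\bigcup_iB_{r_i}(X_i),\qquad
\osc_{B_{2r_i}(X_i)}u\le\lambda_i,\qquad\sum_ir_i^d\lambda_i\le\frac12 .
\]
\end{lemma}

\begin{proof}
For $h\in\mathcal K$ take the balls of Lemma \ref{l:cover}. The set $\overline B_1\setminus\bigcup B_{r_i}(X_i)$ is compact and contains no critical point of $h$. We can therefore choose $\eta_h\in(0,1/2)$ so small that $|Dh|>3\eta_h$ on this set and $4\eta_h\sum r_i^d\le1/4$. Put
\[
\lambda_i:=\osc_{B_{2r_i}(X_i)}h+4\eta_h .
\]
With these data, the conclusion holds for every $\varrho\le\eta_h$ and every function $u$ such that $\|u-h\|_{C^1(\overline B_{3/2})}<2\eta_h$.

By compactness, there are $h_1,\dots,h_N\in\mathcal K$ such that the open $C^1$ balls of centers $h_j$ and radii $\eta_{h_j}$ cover $\mathcal K$. Let $\varrho=\min_j\eta_{h_j}$, and let $\varepsilon_0$ be given by Lemma \ref{l:approx} for $\eta=\varrho$. Then $u$ is at distance less than $2\eta_{h_j}$ from some $h_j$, as required.
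\end{proof}

Note that $\varrho$ was determined by the constant coefficient equation alone. The regularity of $A$ only affects $\varepsilon_0$.

\section{Scaling, iteration and conclusion of the proofs}\label{s:iter}

\begin{proposition}\label{p:iter}
Let $u$ be as in Lemma \ref{l:key}. For every integer $k\ge0$ there is a finite family $\mathcal F_k$ of triples $(Y,r,\lambda)$ such that:
\begin{enumerate}
\item[\rm(a)] $B_{2r}(Y)\subset B_2$, $\ r\le4^{-k}$, $\ \lambda\ge\varrho^k$ and $\ \osc_{B_{2r}(Y)}u\le\lambda$;
\item[\rm(b)] the balls $B_r(Y)$ cover $\{|Du|\le\varrho^k\}\cap B_1$;
\item[\rm(c)] $\sum_{\mathcal F_k}r^d\lambda\le2^{-k}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\mathcal F_0=\{(0,1,1)\}$, and suppose that $\mathcal F_k$ has been constructed. For $(Y,r,\lambda)\in\mathcal F_k$ define
\[
v(X):=\frac{u(Y+rX)-\inf_{B_{2r}(Y)}u}{\lambda},\qquad X\in B_2 .
\]
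Then $0\le v\le1$. Since only a constant was subtracted, $v$ solves \eqref{eq} with coefficients $A(Y+rX)$, and these satisfy \eqref{small} because $r\le1$. Lemma \ref{l:key} provides triples $(X_i,r_i,\lambda_i)$ for $v$. We form $\mathcal F_{k+1}$ by replacing each $(Y,r,\lambda)$ with the triples
\[
(Y+rX_i,\ rr_i,\ \lambda\lambda_i).
\]
Properties (a) and (c) follow at once. For (b), let $Z\in B_1$ satisfy $|Du(Z)|\le\varrho^{k+1}$. Then $Z=Y+rX$ for some triple of $\mathcal F_k$ and some $X\in B_1$, and
\[
|Dv(X)|\le r\varrho^{k+1}/\lambda\le\varrho .
\]
Hence $X$ lies in one of the balls $B_{r_i}(X_i)$.
\end{proof}

Next we reduce a general bounded solution to the regime \eqref{small}. For $X_0\in\overline{\Omega'}$, let $L=A(X_0)^{1/2}$, $M=1+\osc_\Omega u$ and
\[
\tilde u(X):=\frac{u(X_0+sLX)-\inf_\Omega u}{M}.
\]
This function takes values in $[0,1]$ and solves \eqref{eq} with coefficients $L^{-1}A(X_0+sLX)L^{-1}$. We choose $s>0$, depending only on $\varepsilon_0,\Lambda,\theta$ and $\dist(\Omega',\partial\Omega)$, so that $\tilde u$ is defined in $B_2$, \eqref{small} holds with $\varepsilon=\varepsilon_0$, and $s|L|\le1$. In particular $|D\tilde u|\le|Du|$ at corresponding points. A controlled number of the ellipsoids $X_0+sLB_1$ cover $\Omega'$. It therefore suffices to prove Theorems \ref{t:main} and \ref{t:high} in $B_1$, for $u$ as in Proposition \ref{p:iter}. For Theorem \ref{t:high} we also exhaust $\Omega$ by countably many compactly contained subdomains.

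\begin{proof}[Proof of Theorem \ref{t:main}]
Here $\sigma=1$ and $d=0$. Choose $k\geq0$ with $\varrho^{k+1}<\delta\le\varrho^k$. By (a) and (b), the closed $\delta$-neighborhood of $\mathcal V_\delta$ is covered by intervals of lengths $\lambda+2\delta\le3\lambda$, one for each triple in $\mathcal F_k$. By (c), its measure is at most
\[
3\cdot2^{-k}\le6\,\delta^\beta,\qquad\beta:=\frac{\log2}{\log(1/\varrho)} .
\]
The exponent $\beta$ depends only on $p$, because $\varrho$ does.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:high}]
Let $N_k(t)$ be the sum of $r^d$ over the triples of $\mathcal F_k$ for which $t\in u(B_r(Y))$. By (a) and (c), $\int_\R N_k\,dt\le2^{-k}$. Thus $\sum_kN_k$ is integrable, and $N_k(t)\to0$ for almost every $t$. The balls counted in $N_k(t)$ cover $\Cr(u)\cap\{u=t\}\cap B_1$ and have radii at most $4^{-k}$. This set is therefore $\mathcal H^d$-null for almost every $t$.

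If $p<2+\frac1{n-2}$, Theorem \ref{t:Sarsa} gives \eqref{adm} with $\sigma=1$, so $d=n-3$. Otherwise we let $\sigma$ decrease to $\frac{(p-1)(n-2)}{n-1}\ge1$ along a sequence.
\end{proof}

\section{Failure in dimension four}\label{s:ex}

We prove Theorem \ref{t:ex}. It is enough to treat $n=4$, since we can add variables on which nothing depends and extend $A$ by an identity block. Write $X=(x,y)\in\R^2\times\R^2$.

The planar $p$-harmonic saddle is homogeneous of degree $\gamma<2$. As a function of $X$ it has a plane of critical points. On a plane there are Whitney type functions of any smoothness below $2$, so we can add one that vanishes to higher order than the saddle. Near the plane the saddle must be adjusted to the added slope, and we do this first.

\subsection*{Step 1: a family of planar saddles}

We use the hodograph method, as in \cite{IM}. Consider
\begin{equation}\label{ode}
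f''+\kappa(s)\Big(\frac{f'}s-\frac{4f}{s^2}\Big)=0,\qquad\kappa(s)=1+(p-2)\frac{s^2}{1+s^2}.
\end{equation}
By the Frobenius method there is a solution $f(s)=s^2g(s^2)$, with $g$ analytic near $0$ and $g(0)>0$. The function $N=sf'/f$ satisfies $N(0)=2$ and
\[
sN'=N-N^2+\kappa(4-N).
\]
The right side is positive at $N=3/2$ and negative at $N=4$. Hence $3/2<N<4$ and $f>0$ on $(0,\infty)$, and both $f$ and $f'$ tend to infinity.

In the variable $s^{-2}$, infinity is a regular singular point of \eqref{ode}. The corresponding powers of $s$ are the two roots $\mu,\mu'$ of the quadratic in \eqref{mu}. Since $\mu+\mu'=2-p<0$, we have $\mu'<-2$ and $\mu-\mu'>4$. The solution that behaves like $s^{\mu'}$ decays, so $f$ is not a multiple of it. After multiplying $f$ by a positive constant we thus have, for large $s$,
\begin{equation}\label{infty}
s^{-\mu}f(s)=g_0(s^{-2})+s^{\mu'-\mu}\big(g_1(s^{-2})+g_2(s^{-2})\log s\big),
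\end{equation}
with $g_0,g_1,g_2$ analytic near $0$ and $g_0(0)=1$.

For $\xi=|\xi|(\cos\vartheta,\sin\vartheta)$ and $e\in\R^2\setminus\{0\}$ define
\[
\Phi(\xi,e):=|e|^\mu f\big(|\xi|/|e|\big)\cos2\vartheta,\qquad\Phi(\xi,0):=|\xi|^\mu\cos2\vartheta .
\]
Then $\Phi$ is homogeneous of degree $\mu$. It is $C^4$ on $\R^4\setminus\{0\}$, by \eqref{infty} and the form of $f$ near $0$. For $|e|=1$ and $s=|\xi|$,
\[
\det D_\xi^2\Phi=-\frac{f^2}{s^4}\Big(\kappa(4-N)^2\cos^22\vartheta+4(N-1)^2\sin^22\vartheta\Big)<0,
\]
also at $\xi=0$. For $e=0$ and $\xi\ne0$ the same formula holds with $f=s^\mu$, $N=\mu$ and $\kappa=p-1$.

If $e\ne0$, the map $\xi\mapsto D_\xi\Phi$ is a proper local diffeomorphism of $\R^2$, hence a diffeomorphism. If $e=0$, it is given in complex notation by $s^{\mu-1}\exp(i\vartheta)(\mu\cos2\vartheta-2i\sin2\vartheta)$. This is a covering of the punctured plane of degree $-1$, hence a bijection. So $x=D_\xi\Phi(\xi,e)$ can be solved for $\xi=\xi(x,e)$, and the Legendre transform
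\[
U(x,e):=x\cdot\xi-\Phi(\xi,e)
\]
is $C^3$ on $\R^4\setminus\{0\}$, with $D_xU=\xi$ and $D^2_xU=(D^2_\xi\Phi)^{-1}$. Set
\[
Z:=(D_xU,e)\in\R^4\setminus\{0\},\qquad F:=|Z|^{p-2}Z .
\]
Inverting a $2\times2$ matrix exchanges its diagonal entries, up to a common factor. In the polar frame of $\xi$, equations \eqref{ode} and \eqref{mu} therefore say precisely that
\begin{equation}\label{divF}
\partial_{x_1}F_1+\partial_{x_2}F_2=0 .
\end{equation}

We say that a function $H$ on $\R^4\setminus\{0\}$ has \emph{weight} $m$ if $H(tx,t^{\gamma-1}e)=t^mH(x,e)$ for $t>0$. If $H$ is also continuous, then $|H|\le C\rho^m$, where
\[
\rho:=|x|+|e|^{1/(\gamma-1)} .
\]
A derivative in $x$ lowers the weight by $1$, and a derivative in $e$ lowers it by $\gamma-1$. Since $(\gamma-1)(\mu-1)=1$, the functions $U$, $Z$ and $F$ have weights $\gamma$, $\gamma-1$ and $q:=(p-1)(\gamma-1)$. Moreover $|Z|\ge c\rho^{\gamma-1}$. Functions of positive weight are extended by $0$ at the origin.

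\subsection*{Step 2: a potential for the flux}

Define an antisymmetric $4\times4$ matrix $P(x,e)$, of weight $q+1$, by $P_{34}=0$ and
\[
P_{12}=\int_0^1\big(x_2F_1(tx,e)-x_1F_2(tx,e)\big)dt,\qquad
P_{ij}=x_j\int_0^1F_i(tx,e)\,t\,dt
\]
for $i\in\{3,4\}$ and $j\in\{1,2\}$. When $(x,e)$ ranges in a compact subset of $\R^4\setminus\{0\}$, we have $ct\le\rho(tx,e)\le C$. Since $q-2(\gamma-1)>1-\gamma$, the derivatives of order at most two of $(x,e)\mapsto F(tx,e)$ are then bounded by the integrable function $Ct^{1-\gamma}$. Hence $P$ is $C^2$ on $\R^4\setminus\{0\}$. Differentiating under the integral sign and using \eqref{divF}, we get
\begin{equation}\label{pot}
\partial_{x_1}P_{i1}+\partial_{x_2}P_{i2}=F_i,\qquad i=1,\dots,4 .
\end{equation}

\subsection*{Step 3: a Whitney type function}

This step is a standard self-similar variant of \cite{W}. Let $\ell=\gamma+\theta\in(\gamma,2)$, $r=4^{-1/\ell}<1/2$ and $Q=[-1,1]^4$. Let $T_0,\dots,T_3$ be the four maps $X\mapsto rX+(0,0,\pm\frac12,\pm\frac12)$. The cubes $T_iQ$ are disjoint and lie in the interior of $Q$. Choose a smooth function $\psi$, even in $x$ and supported in the interior of $Q$, such that $\psi=i/4$ near $T_iQ$. For a word $J=i_1\cdots i_k$ put $T_J=T_{i_1}\circ\dots\circ T_{i_k}$, and define
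\[
\phi:=\sum_{k\ge0}4^{-k}\sum_{|J|=k}\psi\circ T_J^{-1},\qquad E:=\bigcap_{k\ge0}\bigcup_{|J|=k}T_JQ\subset\{x=0\}.
\]
The series converges in $C^1$, because $\ell>1$. Each term is locally constant near $E$, so $D\phi=0$ on $E$. At the point of $E$ with address $i_1i_2\cdots$, the value of $\phi$ is $\sum_k i_k4^{-k}$. Thus
\begin{equation}\label{onto}
\phi(E)=[0,1].
\end{equation}
Given $X\in Q\setminus E$, let $J$ be the longest word with $X\in T_JQ$, and let $\tau=r^{|J|}$. Near $X$, $\phi$ differs by a constant from $\tau^\ell\psi\circ T_J^{-1}$. Since $|D_x\psi|\le C|x|$, at the point $X$ we have
\begin{equation}\label{phi}
|x|\le2\tau,\qquad|D_x\phi|\le C|x|\tau^{\ell-2},\qquad|D^j\phi|\le C\tau^{\ell-j}\quad(j=1,2,3).
\end{equation}

\subsection*{Step 4: the solution and its flux}

Let $0<\varepsilon<1$ and $e(X):=\varepsilon D_y\phi(X)$. For a function $H(x,e)$ we write $\widehat H(X)=H(x,e(X))$, and from now on $\rho$ stands for $\widehat\rho$. All constants are independent of $\varepsilon$.

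The function $\rho$ is continuous and vanishes on $E$. By \eqref{phi} and $\ell>\gamma$, we have $\rho\le C\tau$ off $E$. Since $\ell<2$, on the set $\{\rho>0\}$ this gives
\begin{equation}\label{phi2}
|D_x\phi|\le C\rho^{\ell-1},\qquad|D^2\phi|\le C\rho^{\ell-2},\qquad|D^3\phi|\le C\rho^{\ell-3}.
\end{equation}
If $H$ is $C^1$ of weight $m$, it follows that
\begin{equation}\label{chain}
|D\widehat H|\le C\rho^{m-1}+C\rho^{m-\gamma+1}\rho^{\ell-2}\le C\rho^{m-1}\qquad\text{on }\{\rho>0\}.
\end{equation}
Applied to $H=|e|^{1/(\gamma-1)}$, this shows that $\rho$ is Lipschitz in $Q$. It then shows that, when $m>1$, $\widehat H$ is $C^1$ in $Q$ with zero gradient on $\{\rho=0\}$.

Define
\[
u:=\widehat U+\varepsilon\phi,\qquad V_i:=\sum_{j=1}^4\partial_{X_j}\widehat P_{ij}.
\]
Both $u$ and $\widehat P$ are $C^1$. Since $\widehat P$ is antisymmetric, $\dv V=0$ in the sense of distributions. On $\{\rho=0\}$ we have $D\phi=0$, hence $Du=0$ and $V=0$. Also $u=\varepsilon\phi$ on $E$. By \eqref{onto}, the critical values of $u$ contain $[0,\varepsilon]$.

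On $\{\rho>0\}$, the chain rule and \eqref{pot} give
\[
Du-\widehat Z=\varepsilon(D_x\phi,0)+\sum_{k=1}^2\widehat{\partial_{e_k}U}\,De_k,\qquad
V_i-\widehat F_i=\sum_{j=1}^4\sum_{k=1}^2\widehat{\partial_{e_k}P_{ij}}\;\partial_{X_j}e_k .
\]
Here $\partial_{e_k}U$ and $\partial_{e_k}P$ are $C^1$, of weights $1$ and $q+2-\gamma$. Let $\omega=\widehat Z/|\widehat Z|$. From \eqref{phi2} and \eqref{chain} we obtain
\[
\frac{Du}{|\widehat Z|}=\omega+R_1,\qquad\frac{V}{|\widehat Z|^{p-1}}=\omega+R_2,
\]
where
\begin{equation}\label{errors}
|D\omega|\le C\rho^{-1},\qquad|R_j|\le C\varepsilon\rho^\theta,\qquad|DR_j|\le C\varepsilon\rho^{\theta-1}\qquad(j=1,2).
\end{equation}

\subsection*{Step 5: the coefficients}

For $\mathbf a,\mathbf b\in\R^4$ with $\mathbf a\cdot\mathbf b>0$, define
\[
\mathbf z:=(\mathbf a\cdot\mathbf b)^{\frac{2-p}{p}}\mathbf b,\qquad
\mathcal A(\mathbf a,\mathbf b):=I-\frac{\mathbf a\otimes\mathbf a}{|\mathbf a|^2}+\frac{\mathbf z\otimes\mathbf z}{\mathbf z\cdot\mathbf a}.
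\]
This symmetric matrix depends smoothly on $(\mathbf a,\mathbf b)$ and maps $\mathbf a$ to $\mathbf z$. Therefore
\[
\langle\mathcal A\mathbf a,\mathbf a\rangle^{\frac{p-2}2}\mathcal A\mathbf a=\mathbf b .
\]
Moreover $\mathcal A(t\mathbf a,t^{p-1}\mathbf b)=\mathcal A(\mathbf a,\mathbf b)$ for $t>0$, and $\mathcal A(\omega,\omega)=I$ for every unit vector $\omega$. For $\varepsilon$ small, set
\[
A:=\mathcal A(Du,V)=\mathcal A(\omega+R_1,\omega+R_2)\ \text{ on }\{\rho>0\},\qquad A:=I\ \text{ on }\{\rho=0\}.
\]
Then $\langle ADu,Du\rangle^{\frac{p-2}2}ADu=V$ everywhere, so $u$ is a weak solution of \eqref{eq}.

It remains to estimate $A$. By \eqref{errors} and the identity $\mathcal A(\omega,\omega)\equiv I$,
\[
|A-I|\le C\varepsilon\rho^\theta,\qquad
|DA|\le C\sum_{j=1}^2\big(|DR_j|+|R_j||D\omega|\big)\le C\varepsilon\rho^{\theta-1}.
\]
Let $X,X'\in Q$ with $\rho(X')\le\rho(X)$, and recall that $\rho$ is Lipschitz. If $|X-X'|<c\rho(X)$ with $c$ small, then $\rho\ge\rho(X)/2$ on the segment joining the two points, and we use the bound on $DA$. Otherwise we use the bound on $A-I$ at both points. In either case
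\[
|A(X)-A(X')|\le C\varepsilon|X-X'|^\theta .
\]
Thus $\|A-I\|_{C^{0,\theta}(Q)}\le C\varepsilon$, which completes the proof of Theorem \ref{t:ex}. \qed

\end{document}
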